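\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\cont}{\mathcal{C}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[One-dimensional maximal ideal spaces]{The one-dimensional maximal ideal spaces of nontrivial uniform algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the one-dimensional compact metrizable spaces $X$ that occur as the maximal ideal space of a uniform algebra other than $\cont(X)$. They are the spaces in which some two distinct points are joinable in the sense of shape theory. The condition is necessary in every dimension, by an extension of the Shilov idempotent theorem. This yields a nondegenerate continuum that is not the maximal ideal space of any nontrivial uniform algebra. The plane contains no such continuum: every compact planar set that is not totally disconnected, the pseudo-arc for example, is the maximal ideal space of a nontrivial uniform algebra.
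\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

In \cite{Sh53}, Shilov proved that a commutative Banach algebra has an idempotent for each open and closed subset of its maximal ideal space. It follows that a uniform algebra with a totally disconnected maximal ideal space $X$ must be $\cont(X)$. Which other spaces have this property? Gelfand \cite{Ge57} posed the question for the interval in 1957, and it is recorded as open in \cite{FH07} and \cite{FI25}. Wilken \cite{Wi69} showed that a strongly regular uniform algebra on the interval is trivial, while Feinstein and Izzo \cite{FI25} showed that being regular on the interval is not enough. Izzo \cite{Iz24} constructed the first nontrivial uniform algebra whose maximal ideal space is one-dimensional and has trivial first cohomology. He also asked whether the planar sets with empty interior and connected complement force triviality \cite[Question 1.9]{Iz24}. As far as we know, no space containing a nondegenerate continuum has been shown to force triviality.

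Throughout, $X$ is a compact metrizable space. A uniform algebra $A$ on $X$ is {\em nontrivial} if $A\neq\cont(X)$, and {\em natural} if its maximal ideal space is $X$. Examples of natural algebras are $\Po(X)$ and $\R(X)$, the closures of the polynomials and of the rational functions with poles off $X$, when $X\subset\C^n$ is polynomially convex and rationally convex, respectively. Two points $x,y\in X$ lie in the same {\em Gleason part} if
\[
	\|x-y\|_A=\sup\{|f(x)-f(y)|:f\in A,\ \|f\|\leq 1\}
\]
is less than $2$. If this happens for some $x\neq y$, then $A$ is nontrivial.

The topological notion we need is due to Krasinkiewicz and Minc \cite{KM79}. Embed $X$ in a finite or countable product $Q$ of closed discs. The points $x,y\in X$ are {\em joinable} in $X$ if there is a continuous family of paths $\omega_t:[0,1]\to Q$, $t\geq0$, from $x$ to $y$, such that each neighborhood of $X$ contains $\omega_t$ for all large $t$. By the Tietze theorem, a continuous map between two such spaces extends to the ambient products. So continuous maps preserve joinability, and the notion does not depend on the embedding. Any two points of a planar continuum are joinable, even if the continuum contains no arc, whereas a solenoid has pairs of points that are not joinable (see Section~\ref{sec_other}).

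In this paper we answer the question completely in dimension one: {\em a compact metrizable space of dimension at most one is the maximal ideal space of a nontrivial uniform algebra if and only if it contains two distinct joinable points} (see Section~\ref{sec_curves}). Both alternatives occur among nondegenerate continua. Thus the converse of the above consequence of Shilov's theorem is false. It is true for planar sets, which include those considered by Gelfand and by Izzo.

Our approach has parallels with the treatment of fibered sets by Anderson, Gupta and Stout \cite{AGS19}. They map a compact set onto a base whose continuous functions all pull back into the algebra. Multiplication by high powers then confines hulls and annihilating measures to single fibers, and there they decide what lies in the hull by passing to a graph in a space of higher dimension. Our arguments resemble this scheme in two ways. To construct algebras, we lift a set to a graph lying over a union of complex lines, and locate its hull by multiplying by high powers. To prove triviality, we show that the topology of $X$ can by itself put the functions of the base into the algebra. This is the content of the following theorem, which holds in all dimensions.

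\begin{theorem}\label{thm_main}
Let $A$ be a natural uniform algebra on a compact metrizable space $X$. Then
\[
	A\supseteq\{\psi\in\cont(X):\psi(x)=\psi(y)\ \text{whenever $x$ and $y$ are joinable}\}.
\]
Moreover, any two points in the same Gleason part of $A$ are joinable. In particular, if no two distinct points of $X$ are joinable, then $A=\cont(X)$.
\end{theorem}

Locally constant functions satisfy the condition on $\psi$, so for these algebras the theorem contains the idempotent theorem.

Several of our tools are borrowed. The use of roots to force triviality goes back to \v Cirka (see \cite[Theorem 13.15]{St71}), and our covering spaces play a similar role. Flat Banach bundles are a standard device in function theory on coverings (see \cite{Br06}). Gluing jets at finitely many points is the classical way of forming subalgebras of finite codimension \cite{Ga68}. Passing to a limit of finite stages follows the pattern of \cite{Sto63}, \cite{Co68} and \cite{Iz24}. For the basic facts on polynomial convexity we refer to \cite{St07}.

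\section{Proof of Theorem~\ref{thm_main}}\label{sec_proof}

We rely on the following form of Cartan's Theorem B: {\em if $E$ is a holomorphic Banach vector bundle over a Stein manifold $D$, then the first cohomology group of $D$ with coefficients in the sheaf of holomorphic sections of $E$ vanishes} (see \cite{Bu68} and \cite{Le78}). It provides a holomorphic partition of unity on the universal cover.

\begin{lemma}\label{lem_partition}
Let $D$ be a connected Stein manifold with a complete Riemannian metric. Let $\wt D$ be its universal cover, with distance $d$, deck group $\Gamma$ and a base point $o$. Let $\ell^1_w$ be the space of functions on $\Gamma$ that are summable against the weight $w(\gamma)=1+d(o,\gamma o)$. Then there is a holomorphic map $s=(s_\gamma)_{\gamma\in\Gamma}:\wt D\to\ell^1_w$ such that
\begin{equation}\label{eq_partition}
	\sum_{\gamma}s_\gamma=1\qquad\text{and}\qquad s_{\delta\gamma}(\delta\zeta)=s_\gamma(\zeta)\quad\text{for all}\ \gamma,\delta\in\Gamma.
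\end{equation}
The function $S(\zeta)=\sum_\gamma|s_\gamma(\zeta)|\,(1+d(\zeta,\gamma o))$ is bounded on the preimage of each compact subset of $D$.
\end{lemma}

\begin{proof}
Since $w(\delta\gamma)\leq w(\delta)w(\gamma)$, left translations are bounded operators on $\ell^1_w$. They define a flat Banach bundle $E=\wt D\times_\Gamma\ell^1_w$ over $D$, in which the elements with sum zero form a subbundle $E_0$. Locally, $E$ has holomorphic sections with sum one. Their differences form a cocycle with values in $E_0$, and splitting this cocycle gives a global section with sum one. Such a section is a map $s$ satisfying \eqref{eq_partition}. The function $S$ is $\Gamma$-invariant, and it is locally bounded because $S(\zeta)\leq(1+d(\zeta,o))\|s(\zeta)\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Choose a sequence of generators of $A$ of norm at most $1$. Use them to embed $X$ in the countable product $Q$ of closed discs of radius $2$. Let $\pr_n$ be the projection to the first $n$ coordinates, and let $K_n$ be the polynomial hull of $\pr_n(X)$. A point of $\bigcap_n\pr_n^{-1}(K_n)$ defines a character of $A$. Since $A$ is natural, this intersection is $X$.

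The set $K_{n+1}$ projects into $K_n$. So we can choose, inductively, Stein open sets $D_n\supset K_n$ with finitely many components, such that $D_n$ lies in the $1/n$-neighborhood of $K_n$ and $D_{n+1}$ projects into $D_n$. Let $U_n=Q\cap\pr_n^{-1}(D_n)$. This is the product of $D_n$ with a convex set. By compactness, the decreasing sequence $\{U_n\}$ is a neighborhood basis of $X$ in $Q$.

Give each component of $D_n$ a complete Riemannian metric and apply Lemma~\ref{lem_partition} to it. Let $C_n\geq1$ bound all the resulting functions $S$ over $\pr_n(X)$, and set
\[
	\eps_n=\frac{2^{-n}}{C_1C_2\cdots C_n}.
\]
For a path $\omega$ in $U_n$, let $\ell_n(\omega)$ be the distance between the endpoints of a lift of $\pr_n\circ\,\omega$ to the universal cover. For $x,y\in X$, define
\[
	c_k(x,y)=\inf\Big\{\sum_{n=1}^k\eps_n\ell_n(\omega):\omega\ \text{is a path in $U_k$ from $x$ to $y$}\Big\}.
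\]
This is a pseudometric on $X$ with values in $[0,\infty]$.

\medskip
\noindent{\em Claim 1. If $\varphi:X\to\rl$ is bounded and $|\varphi(x)-\varphi(y)|\leq c_k(x,y)$ for all $x,y$, then there is an $f\in A$ with $|f-\varphi|\leq1$ on $X$.}
\medskip

By the Oka--Weil theorem, $g\circ\pr_k\in A$ for every $g$ holomorphic on $D_k$. So it suffices to find, on each component $D$ of $D_k$ that meets $\pr_k(X)$, a holomorphic function $g$ with $|g(\pr_kx)-\varphi(x)|\leq1$ whenever $x\in X$ and $\pr_kx\in D$.

For $n\leq k$, let $M_n$ be the universal cover of the component of $D_n$ into which $D$ projects. Write $d_n$, $\Gamma_n$, $o_n$ and $s^n$ for the corresponding objects in Lemma~\ref{lem_partition}. The projection lifts to a holomorphic map $p_n:M_k\to M_n$, which is equivariant for a homomorphism $\Gamma_k\to\Gamma_n$. Let
\[
	M=M_1\times\cdots\times M_k,\qquad \rho=\sum_{n=1}^k\eps_nd_n,\qquad p=(p_1,\dots,p_k):M_k\to M.
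\]
Then $\Gamma_k$ acts on $M$ by isometries of $\rho$, and $p$ is equivariant.

Let $\wt X$ be the set of pairs $(x,\xi)\in X\times M_k$ with $\xi$ lying over $\pr_kx$. If $(x,\xi)$ and $(x',\xi')$ are in $\wt X$, then a path from $\xi$ to $\xi'$ gives a path $\omega$ in $U_k$ from $x$ to $x'$ with $\ell_n(\omega)=d_n(p_n\xi,p_n\xi')$ for all $n\leq k$. Hence $|\varphi(x)-\varphi(x')|\leq\rho(p\xi,p\xi')$. It follows that
\[
	\Phi(\zeta)=\inf\{\varphi(x)+\rho(\zeta,p\xi):(x,\xi)\in\wt X\},\qquad\zeta\in M,
\]
satisfies $\Phi(p\xi)=\varphi(x)$ for $(x,\xi)\in\wt X$. Also, $\Phi$ is $\Gamma_k$-invariant and $1$-Lipschitz for $\rho$.

Consider the operators
\[
	(T_n\Phi)(\zeta)=\sum_{\gamma\in\Gamma_n}s^n_\gamma(\zeta_n)\,\Phi(\zeta_1,\dots,\zeta_{n-1},\gamma o_n,\zeta_{n+1},\dots,\zeta_k),
\]
and put $G=T_1\cdots T_k\Phi$. Since $\Phi$ grows at most linearly, all the sums converge absolutely, and $G(\zeta)$ is a bounded multilinear form evaluated at $s^1(\zeta_1),\dots,s^k(\zeta_k)$. Thus $G$ is holomorphic on $M$. By \eqref{eq_partition} it is $\Gamma_k$-invariant, so $G\circ p$ descends to a holomorphic function $g$ on $D$.

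Suppose $\zeta_n$ lies over $\pr_n(X)$. Since $\sum_\gamma s^n_\gamma=1$, we have
\[
	|(T_n\Phi-\Phi)(\zeta)|\leq\eps_n\sum_\gamma|s^n_\gamma(\zeta_n)|\,d_n(\zeta_n,\gamma o_n)\leq\eps_nC_n,
\]
whatever the other coordinates of $\zeta$ may be. Therefore, at a point $\zeta=p\xi$ with $(x,\xi)\in\wt X$,
\[
	|G-\Phi|\leq\sum_{n=1}^k|T_1\cdots T_{n-1}(T_n\Phi-\Phi)|\leq\sum_{n=1}^kC_1\cdots C_n\,\eps_n<1.
\]
This proves Claim 1. The point is that the bound does not depend on $k$.

\medskip
\noindent{\em Claim 2. Suppose that, as $k\to\infty$ along a subsequence, $x_k\to x$ and $y_k\to y$ in $X$, and $c_k(x_k,y_k)$ stays bounded. Then $x$ and $y$ are joinable.}
\medskip

There are paths $\omega_k$ in $U_k$ from $x_k$ to $y_k$ such that, for each fixed $n$, the numbers $\ell_n(\omega_k)$, $k\geq n$, are bounded. Add the segments $[x,x_k]$ and $[y_k,y]$ to obtain paths $\sigma_k$ from $x$ to $y$. For fixed $n$ and large $k$, the path $\sigma_k$ lies in $U_n$, and $\ell_n(\sigma_k)$ is bounded.

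The metric on the universal cover is complete, so a bounded set contains only finitely many points over $\pr_ny$. Hence the $\sigma_k$ fall into finitely many homotopy classes of paths in $U_n$ from $x$ to $y$. A diagonal argument gives a subsequence $\{\sigma_{k_j}\}$ such that, for each $n$, the paths with $j\geq n$ lie in $U_n$ and are homotopic there with fixed endpoints. Now concatenate the homotopies from $\sigma_{k_n}$ to $\sigma_{k_{n+1}}$ in $U_n$, for $n=1,2,\dots$. The resulting family joins $x$ and $y$, which proves Claim 2.

\medskip
Let $\psi\in\cont(X)$ take equal values at joinable points. We may assume that $\psi$ is real. Fix $\eta>0$, and let
\[
	Z=\{(x,y)\in X\times X:|\psi(x)-\psi(y)|\geq\eta\}.
\]
This compact set contains no joinable pair, so $\inf_Zc_k\to\infty$ by Claim 2. Choose $k$ so that $\eta\,c_k\geq2\|\psi\|$ on $Z$, and set
\[
	\varphi(x)=\inf_{y\in X}\big(\psi(y)+\eta\,c_k(x,y)\big).
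\]
Treating the cases $(x,y)\in Z$ and $(x,y)\notin Z$ separately, we get $\psi-\eta\leq\varphi\leq\psi$. Claim 1 applies to $\varphi/\eta$, so $\dist(\psi,A)\leq2\eta$. As $\eta$ is arbitrary, $\psi\in A$.

Finally, suppose $x$ and $y$ are not joinable, and let $R>2$. By Claim 2, $c_k(x,y)\geq R$ for some $k$. Claim 1 gives an $f\in A$ within distance $1$ of $\min(c_k(x,\cdot),R)$. Then $\|f-R/2\|\leq R/2+1$ and $|f(x)-f(y)|\geq R-2$. Letting $R\to\infty$, we obtain $\|x-y\|_A=2$.
\end{proof}

\section{One-dimensional spaces}\label{sec_curves}

We now show that, in dimension one, Theorem~\ref{thm_main} gives the only obstruction.

\begin{theorem}\label{thm_curves}
Let $X$ be a compact metrizable space with $\dim X\leq1$. If $x,y\in X$ are distinct joinable points and $\eps>0$, then there is a natural uniform algebra $A$ on $X$ with $\|x-y\|_A\leq\eps$.
\end{theorem}

We will use Freudenthal's theorem (see \cite[Section 1.13]{En78}): {\em a compact metrizable space of dimension at most one is the limit of an inverse sequence of finite graphs with piecewise linear bonding maps.} If $X$ is the limit of $b_n:G_{n+1}\to G_n$, we write $x_n$ for the image in $G_n$ of a point $x\in X$. Homotopies of paths always fix the endpoints.

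\begin{lemma}\label{lem_paths}
Let $X$ be the limit of an inverse sequence of finite graphs $G_n$ with continuous bonding maps $b_n$. If $x$ and $y$ are joinable in $X$, then there are paths $\sigma_n$ in $G_n$ from $x_n$ to $y_n$ such that $b_n\circ\sigma_{n+1}$ is homotopic to $\sigma_n$ for all $n$.
\end{lemma}

\begin{proof}
Let $\{\omega_t\}$ join $x$ and $y$ in $Q\supset X$. The projection $X\to G_n$ extends to a map $q_n$ from a neighborhood of $X$ into $G_n$. For large $t$, the homotopy class of $q_n\circ\omega_t$ does not depend on $t$; let $\sigma_n$ represent it. On a small enough neighborhood of $X$, the maps $q_n$ and $b_n\circ q_{n+1}$ are homotopic along shortest arcs in $G_n$, and this homotopy is stationary on $X$.
\end{proof}

The algebra will be assembled from holomorphic functions on small open sets. A {\em cell} in $\C^m$ is the image of a nonempty bounded convex open set under a polynomial automorphism of $\C^m$. Let $V$ be a cell and $a,b\in V$. A {\em filling} of $(V,a,b)$ consists of cells $V_1,\dots,V_k$ with union $V$, and points $a=p_0,p_1,\dots,p_k=b$ with $p_{i-1},p_i\in V_i$, that have the following property:
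\begin{quote}
if $g_i$ is holomorphic on $V_i$ and $g_i=g_{i+1}$ near $p_i$ for $1\leq i<k$, then all the $g_i$ are restrictions of one holomorphic function on $V$.
\end{quote}
By the identity theorem, two cells with $V_1\cup V_2=V$, $a\in V_1$, $b\in V_2$ and $V_1\cap V_2$ connected give a filling, for any choice of $p_1\in V_1\cap V_2$. Replacing each $(V_i,p_{i-1},p_i)$ in a filling by a filling of it gives a filling again. We call a filling {\em trivial} if every $V_i$ equals $V$; in that case the intermediate points are arbitrary.

\begin{lemma}\label{lem_fill}
For every $\delta>0$, the triple $(V,a,b)$ has a filling with $\diam V_i<\delta$ and $p_{i-1}\neq p_i$ for all $i$.
\end{lemma}

\begin{proof}
An automorphism is uniformly continuous on bounded sets, so we may assume that $V$ is convex. Let $\lambda$ be one of the $2m$ real coordinates. Choose $t$ in the middle third of the interval $\lambda(V)$, different from $\lambda(a)$ and $\lambda(b)$.

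If $a$ and $b$ lie on opposite sides of $\{\lambda=t\}$, then for small $\eta>0$ the convex sets $V\cap\{\lambda<t+\eta\}$ and $V\cap\{\lambda>t-\eta\}$, in a suitable order, give a filling. If $a$ and $b$ lie on the same side, take the trivial filling $V_1=V_2=V$ with $p_1$ on the other side, and then cut both copies of $V$ in this way.

In either case, the $\lambda$-width of each piece is at most $3/4$ of that of $V$, and no other width increases. Repeating this for all the coordinates makes the diameters less than $\delta$. One more trivial filling of each piece makes consecutive points distinct.
\end{proof}

Let $T$ be a finite connected one-dimensional simplicial complex. A {\em model} on $T$ in $\C^m$ assigns a cell $V_e$ to each edge $e$ and a point $p_v$ to each vertex $v$, so that $p_v\in V_e$ whenever $v\in e$. Let $\alpha=(v_0,e_1,v_1,\dots,e_k,v_k)$ be an edge path with $k\geq1$. A {\em continuation} along $\alpha$ is a sequence of holomorphic functions $g_i$ on $V_{e_i}$ such that $|g_i|\leq1$ for all $i$, and $g_i=g_{i+1}$ near $p_{v_i}$ for $i<k$. We set
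\[
	\Delta(\alpha)=\sup|g_k(p_{v_k})-g_1(p_{v_0})|,
\]
where the supremum is over all continuations along $\alpha$. An edge path is {\em reduced} if it never traverses an edge and then immediately returns along it. The following two operations do not increase $\Delta$.

{\em Subdivision.} Choose a filling of $(V_e,p_v,p_{v'})$ for each edge $e=vv'$, and subdivide $e$ into as many edges as the filling has cells. This gives a model on the subdivided complex. By the definition of a filling, a continuation along the subdivided path comes from a continuation along $\alpha$.

{\em Pull-back.} Let $b:T'\to T$ be simplicial. For each edge $e'$ of $T'$, choose an edge $e\supseteq b(e')$ of $T$ and put $V_{e'}=V_e$. For each vertex $v'$, put $p_{v'}=p_{b(v')}$. Suppose that $\alpha$ is reduced, and that $\alpha'$ is an edge path in $T'$ whose image is homotopic to $\alpha$. Then $\Delta(\alpha')\leq\Delta(\alpha)$.

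To see this, note that a continuation along $\alpha'$ determines a germ at each vertex of the path. If $b$ collapses a step, then the germs before and after that step coincide, and we delete the step. If the remaining path in $T$ traverses an edge and immediately returns along it, then the two functions involved are equal, since cells are connected. Again the germs before and after coincide, and we delete both steps. Finitely many deletions lead to a continuation along $\alpha$ with the same first and last germs.

The next lemma pulls the cells of a model apart at an arbitrarily small cost in $\Delta$. A hat denotes the polynomial hull.

\begin{lemma}\label{lem_lift}
Consider a model on $T$ in $\C^m$ whose cells have diameter less than $\delta$, and in which adjacent vertices have distinct points. Suppose that $\Delta(\alpha)<\eps$. Let $\V$ be the vertex set of $T$, and let $\pr:\C^m\times\C^{\V}\to\C^m$ be the projection. Then there is a model on $T$ in $\C^m\times\C^{\V}$, with cells $W_e$ and points $q_v$, such that
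\begin{itemize}
	\item[(a)] $\pr(W_e)=V_e$ and $\pr(q_v)=p_v$;
	\item[(b)] $\Delta(\alpha)<\eps$ in the new model;
	\item[(c)] $\overline W_e\cap\overline W_{e'}=\emptyset$ whenever $e\cap e'=\emptyset$;
	\item[(d)] if $Y=\bigcup_e\overline W_e$, then each point of $\pr(\widehat Y)$ is within $2\delta$ of some $p_v$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $\Delta_N(\alpha)$ in the same way as $\Delta(\alpha)$, but require only that $g_i-g_{i+1}$ vanish to order at least $N$ at $p_{v_i}$. By Montel's theorem, $\Delta_N(\alpha)$ decreases to $\Delta(\alpha)$ as $N\to\infty$. Fix $N\geq1$ with $\Delta_N(\alpha)<\eps$.

Let $\{u_v\}$ be the standard basis of $\C^{\V}$, and let $w_v$ be the corresponding coordinates. For each edge $e=vv'$, Hermite interpolation gives a polynomial $h_e$ on $\C^m$ such that $h_e-1$ and $h_e$ vanish to order at least $N$ at $p_v$ and $p_{v'}$, respectively. For $r>0$, put
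\begin{gather*}
	H_e=h_eu_v+(1-h_e)u_{v'},\qquad q_v=(p_v,u_v),\\
	W_e=\{(z,w):z\in V_e,\ |w-H_e(z)|<r\}.
\end{gather*}
Each $W_e$ is a cell, these data form a model, and (a) holds.

Let $\{g_i\}$ be a continuation along $\alpha$ in the new model. Both $H_{e_i}-u_{v_i}$ and $H_{e_{i+1}}-u_{v_i}$ vanish to order at least $N$ at $p_{v_i}$. So the functions $z\mapsto g_i(z,H_{e_i}(z))$ are admissible in the definition of $\Delta_N(\alpha)$. This gives (b), for every $r$.

Let $\Lambda_e$ be the graph of $H_e$ over $\overline V_e$, and let $\Lambda=\bigcup_e\Lambda_e$. The set $\Lambda_e$ lies over the complex line through $u_v$ and $u_{v'}$. Disjoint edges give disjoint lines, so (c) holds for small $r$.

Now let $(z^0,w^0)\in\widehat\Lambda$. The equation $\sum_vw_v=1$ holds on $\Lambda$, and hence on $\widehat\Lambda$. So $w^0_v\neq0$ for some $v$. Suppose that $|z^0-p_v|>\delta$. Choose an affine function $P(z)$ with $|P|\leq1$ on the closed ball of radius $\delta$ about $p_v$, and with $|P(z^0)|>1$. If $v\in e$, then $\overline V_e$ lies in this ball. If $v\notin e$, then $w_v=0$ on $\Lambda_e$. Thus the polynomials $P^jw_v$, $j\geq1$, are uniformly bounded on $\Lambda$ but unbounded at $(z^0,w^0)$, which is a contradiction. Hence $|z^0-p_v|\leq\delta$. Since $\widehat\Lambda$ has arbitrarily small polynomially convex neighborhoods, (d) holds for small $r$.
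\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_curves}]
We first note that it suffices to construct the algebra on a closed subset $X'$ that contains $x$ and $y$. Indeed, if $B$ is natural on $X'$, then
\begin{equation}\label{eq_extend}
	A=\{f\in\cont(X):f|X'\in B\}
\end{equation}
is a uniform algebra on $X$ with $\|x-y\|_A\leq\|x-y\|_B$. A character of $A$ that annihilates all the functions vanishing on $X'$ factors through $B$, and any other character is evaluation at a point of $X\setminus X'$. So $A$ is natural.

Write $X$ as the limit of finite graphs $G_n$ with piecewise linear bonding maps $b_n$, and let $\sigma_n$ be as in Lemma~\ref{lem_paths}. After dropping finitely many terms, we have $x_n\neq y_n$ for all $n$. By the preceding remark, we may replace each $G_n$ by the component containing $\sigma_n$. Fix a metric on each $G_n$.

We construct triangulations $T_n$ of $G_n$, having $x_n$ and $y_n$ as vertices, and models on $T_n$ in $\C^{m_n}$, where $m_1<m_2<\cdots$. Let $\alpha_n$ be the reduced edge path in $T_n$ that is homotopic to $\sigma_n$. Let $Y_n\subset\C^{m_n}$ be the union of the closures of the cells, and let $\pr:\C^{m_{n+1}}\to\C^{m_n}$ be the projection. We require the following for all $n$.
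\begin{itemize}
	\item[(1)] $\Delta(\alpha_n)<\eps$.
	\item[(2)] Each edge $e'$ of $T_{n+1}$ has a {\em parent} edge $e$ of $T_n$, with $b_n(e')\subseteq e$ and $\pr(V_{e'})\subseteq V_e$.
	\item[(3)] For each edge $e'$ of $T_{n+1}$, the set $\pr(V_{e'})$ and the images of $e'$ in $G_1,\dots,G_n$ have diameter less than $1/n$.
	\item[(4)] Disjoint edges of $T_{n+1}$ have cells with disjoint closures.
	\item[(5)] Each point of $\pr(\widehat{Y}_{n+1})$ is within $2/n$ of $Y_n$.
	\item[(6)] $\pr(p_{x_{n+1}})=p_{x_n}$ and $\pr(p_{y_{n+1}})=p_{y_n}$.
\end{itemize}

To begin, take $m_1=1$, let every cell be the unit disc, and let every point be $0$. Then $\Delta(\alpha_1)=0$.

Suppose the model on $T_n$ is given. Subdivide $T_n$, using trivial fillings, and triangulate $G_{n+1}$ so that $b_n$ is simplicial and $x_{n+1}$, $y_{n+1}$ are vertices. Pull the model back by $b_n$. Since $b_n\circ\sigma_{n+1}$ is homotopic to $\sigma_n$, the reduced path in the class of $\sigma_{n+1}$ has $\Delta<\eps$. Subdivide with trivial fillings until the images of the edges in $G_1,\dots,G_n$ have diameter less than $1/n$. Then subdivide with the fillings of Lemma~\ref{lem_fill}, for $\delta=1/n$, and call the resulting triangulation $T_{n+1}$. Finally, apply Lemma~\ref{lem_lift}. The new model satisfies (1)--(6).

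For $\zeta\in\C^{\mathbb N}$, let $\zeta^{(n)}$ denote its first $m_n$ coordinates. By (2), $\pr(Y_{n+1})\subseteq Y_n$. So
\[
	Y=\{\zeta\in\C^{\mathbb N}:\zeta^{(n)}\in Y_n\ \text{for all}\ n\}
\]
is a nonempty compact set. Let $\Po(Y)$ be the closure in $\cont(Y)$ of the polynomials in the coordinates. We show that this is the required algebra.

{\em The space $Y$ is homeomorphic to $X$.} Let $L\subset X\times Y$ be the set of pairs $(a,\zeta)$ such that, for each $n$, some edge $e$ of $T_n$ satisfies $a_n\in e$ and $\zeta^{(n)}\in\overline V_e$. This set is closed.

Call a sequence of edges $e_n$ of $T_n$ a {\em thread} if each $e_n$ is the parent of $e_{n+1}$. By (2) and compactness, each thread gives a pair $(a,\zeta)\in L$ with $a_n\in e_n$ and $\zeta^{(n)}\in\overline V_{e_n}$ for all $n$. By (2) and K\"onig's lemma, for each $a\in X$ there is a thread with $a_n\in e_n$ for all $n$. In the same way, for each $\zeta\in Y$ there is a thread with $\zeta^{(n)}\in\overline V_{e_n}$ for all $n$. Thus $L$ projects onto both $X$ and $Y$.

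If $(a,\zeta)$ and $(a,\xi)$ are in $L$, then the corresponding edges of $T_{n+1}$ intersect, and hence so do their cells. By (3), $|\zeta^{(n)}-\xi^{(n)}|\leq2/n$ for all $n$, so $\zeta=\xi$. If $(a,\zeta)$ and $(a',\zeta)$ are in $L$, then the corresponding edges of $T_{n+1}$ intersect, by (4). By (3), $a_j$ and $a'_j$ are within $2/n$ of each other whenever $j\leq n$, so $a=a'$. Hence $L$ is the graph of a homeomorphism, by which we identify $X$ with $Y$. By (6), this identification gives $x^{(n)}=p_{x_n}$ and $y^{(n)}=p_{y_n}$.

{\em The algebra $\Po(Y)$ is natural.} A character of $\Po(Y)$ is given, on polynomials, by evaluation at a point $\zeta\in\C^{\mathbb N}$ with $\zeta^{(n)}\in\widehat Y_n$ for all $n$. By (5), $\dist(\zeta^{(n)},Y_n)\leq2/n$. Projecting, we get $\dist(\zeta^{(j)},Y_j)\leq2/n$ for all $j\leq n$. Letting $n\to\infty$ shows that $\zeta\in Y$.

{\em We have $\|x-y\|_{\Po(Y)}\leq\eps$.} Let $P$ be a polynomial in the first $m_j$ coordinates with $|P|<1$ on $Y$. As $n\to\infty$, the projections of the compact sets $Y_n$ to $\C^{m_j}$ decrease to the projection of $Y$. So $|P|<1$ on $Y_n$ for some $n\geq j$. The restrictions of $P$ to the cells then form a continuation along $\alpha_n$, and (1) gives $|P(x)-P(y)|<\eps$.
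\end{proof}

Together, Theorems~\ref{thm_main} and \ref{thm_curves} give the classification announced in the introduction.

\begin{cor}\label{cor_class}
Let $X$ be a compact metrizable space with $\dim X\leq1$. Two points of $X$ lie in the same Gleason part of some natural uniform algebra on $X$ if and only if they are joinable. The space $X$ is the maximal ideal space of a nontrivial uniform algebra if and only if it contains two distinct joinable points.
\end{cor}

By \eqref{eq_extend}, a compact metrizable space of any dimension carries a nontrivial natural algebra as soon as two distinct points are joinable in one of its one-dimensional closed subsets. We do not know whether joinability in $X$ itself is sufficient when $\dim X\geq2$. Our algebras are countably generated, and we do not know whether finitely many generators always suffice in Theorem~\ref{thm_curves}.

\section{Examples}\label{sec_other}

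We finish by applying the two theorems to some particular spaces.

\subsection*{A continuum that forces triviality}
We construct a one-dimensional continuum in which no two distinct points are joinable. We make no claim of novelty for the space itself.

Let $\Sigma$ be the dyadic solenoid, that is, the set of sequences $(\zeta_0,\zeta_1,\dots)$ in the unit circle with $\zeta_{k+1}^2=\zeta_k$. Choose integers $\nu_k$ with $3\nu_k\equiv1\pmod{2^k}$, and consider the points
\[
	a=(1,1,\dots)\qquad\text{and}\qquad b=\big(e^{2\pi i\nu_k/2^k}\big)_{k\geq0}
\]
of $\Sigma$. Suppose they were joinable, and let $\sigma_k$ be the paths given by Lemma~\ref{lem_paths}. Then $\sigma_0$ is a loop, of degree $\nu$ say, and the argument changes by $2\pi\nu/2^k$ along $\sigma_k$. This forces $3\nu\equiv1\pmod{2^k}$ for all $k$, which is impossible. So $a$ and $b$ are not joinable.

Now let $Z$ be a one-dimensional continuum, and let $E,F\subset Z$ be disjoint closed sets. There is a closed set $S$ with $\dim S\leq0$ whose complement is the union of disjoint open sets $U\supseteq E$ and $U'\supseteq F$. Put
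\[
	Z'=\big((U\cup S)\times\{a\}\big)\cup(S\times\Sigma)\cup\big((U'\cup S)\times\{b\}\big)\subset Z\times\Sigma.
\]
The three pieces are compact and have dimension at most one, so $\dim Z'\leq1$. The projection $Z'\to Z$ is onto and has connected fibers, so $Z'$ is a continuum. The projection $Z'\to\Sigma$ sends the points over $E$ to $a$ and the points over $F$ to $b$. Hence no point over $E$ is joinable to a point over $F$.

Starting from $Z_0=[0,1]$, we iterate this construction. When $Z_n$ has been defined, fix countably many pairs $(E,F)$ of disjoint closed subsets of $Z_n$, such that any two distinct points of $Z_n$ lie in the two members of some pair. A diagonal enumeration ensures that the preimage of each pair is used at some later step. The inverse limit $Z_\infty$ is a continuum of dimension at most one that maps onto $[0,1]$.

Two distinct points of $Z_\infty$ have distinct images in some $Z_n$. So a continuous map $Z_\infty\to\Sigma$ sends one of them to $a$ and the other to $b$, and they are not joinable. By Theorem~\ref{thm_main}, {\em the only uniform algebra with maximal ideal space $Z_\infty$ is $\cont(Z_\infty)$}. In particular, $\R(X)=\cont(X)$ for every rationally convex set $X\subset\C^n$ that is homeomorphic to $Z_\infty$.

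\subsection*{Planar sets}
Any two points $x,y$ of a nondegenerate continuum $Y\subset\C$ are joinable. This is known (see \cite{KM79}), and the proof is short. The components $\Omega_1,\Omega_2,\dots$ of the complement of $Y$ in the Riemann sphere are conformal discs; take $\infty$ as the center of $\Omega_1$. Let $O_n$ be the sphere with the closed concentric disc of radius $1-2^{-n}$ removed from each $\Omega_j$ with $j\leq n$. The sets $O_n$ are connected and form a neighborhood basis of $Y$. A path from $x$ to $y$ in $O_n$ can be moved off the centers and then pushed radially into $O_{n+1}$, by a homotopy in $O_n$. Concatenating these homotopies joins $x$ and $y$.

A nondegenerate planar continuum either contains a segment or is one-dimensional. So Theorem~\ref{thm_curves}, \eqref{eq_extend} and Shilov's theorem show that {\em a compact planar set is the maximal ideal space of a nontrivial uniform algebra if and only if it is not totally disconnected}. This applies to the pseudo-arc, which contains no arc, as well as to the interval. Among the sets in \cite[Question 1.9]{Iz24}, only the totally disconnected ones force triviality.

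\subsection*{Fibered sets}
Let $A$ be a natural uniform algebra on $X$. Let $F$ be a continuous map from $X$ onto a compact metrizable space $T$ in which no two distinct points are joinable; for instance, $T=Z_\infty$. By Theorem~\ref{thm_main}, $g\circ F\in A$ for every $g\in\cont(T)$. Writing $X_t=F^{-1}(t)$, we obtain
\[
	A=\{\psi\in\cont(X):\psi|X_t\in\overline{A|X_t}\ \text{for all}\ t\in T\}.
\]
Indeed, let $\psi$ belong to the right-hand side, and let $\eta>0$. Each $t\in T$ has a neighborhood over which some element of $A$ is within $\eta$ of $\psi$, and a partition of unity on $T$ patches these elements together inside $A$. This is a fiber criterion of the kind used in \cite{AGS19}, except that $F$ need only be continuous: the topology of the base replaces the analytic hypotheses on the fibration.

\begin{thebibliography}{99}

\bibitem{AGS19} J.~T. Anderson, P. Gupta and E.~L. Stout, {\em The rational hull of Rudin's Klein bottle}, Proc. Amer. Math. Soc. {\bf 147} (2019).

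\bibitem{Br06} A. Brudnyi, {\em Holomorphic functions of slow growth on coverings of pseudoconvex domains in Stein manifolds}, Compos. Math. {\bf 142} (2006), 1018--1038.

\bibitem{Bu68} L. Bungart, {\em On analytic fiber bundles. I. Holomorphic fiber bundles with infinite dimensional fibers}, Topology {\bf 7} (1968), 55--68.

\bibitem{Co68} B.~J. Cole, {\em One-point parts and the peak point conjecture}, Ph.D. thesis, Yale University, 1968.

\bibitem{En78} R. Engelking, {\em Dimension Theory}, North-Holland, Amsterdam, 1978.

\bibitem{FH07} J.~F. Feinstein and M.~J. Heath, {\em Regularity and amenability conditions for uniform algebras}, arXiv:1412.7708.

\bibitem{FI25} J.~F. Feinstein and A.~J. Izzo, {\em A nontrivial uniform algebra regular on the Cantor set}, arXiv:2511.14020.

\bibitem{Ga68} T.~W. Gamelin, {\em Embedding Riemann surfaces in maximal ideal spaces}, J. Funct. Anal. {\bf 2} (1968), 123--146.

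\bibitem{Ge57} I.~M. Gelfand, {\em On subrings of the ring of continuous functions}, Uspekhi Mat. Nauk {\bf 12} (1957), no.~1, 249--251.

\bibitem{Iz24} A.~J. Izzo, {\em A nontrivial uniform algebra Dirichlet on its maximal ideal space}, arXiv:2403.19583.

\bibitem{KM79} J. Krasinkiewicz and P. Minc, {\em Generalized paths and pointed $1$-movability}, Fund. Math. {\bf 104} (1979), 141--153.

\bibitem{Le78} J. Leiterer, {\em Banach coherent analytic Fr\'echet sheaves}, Math. Nachr. {\bf 85} (1978), 91--109.

\bibitem{Sh53} G.~E. Shilov, {\em On decomposition of a commutative normed ring in a direct sum of ideals}, Mat. Sbornik {\bf 32} (1953), 353--364.

\bibitem{Sto63} G. Stolzenberg, {\em A hull with no analytic structure}, J. Math. Mech. {\bf 12} (1963), 103--111.

\bibitem{St71} E.~L. Stout, {\em The Theory of Uniform Algebras}, Bogden \& Quigley, Tarrytown-on-Hudson, 1971.

\bibitem{St07} E.~L. Stout, {\em Polynomial Convexity}, Progress in Mathematics 261, Birkh\"auser, Boston, 2007.

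\bibitem{Wi69} D.~R. Wilken, {\em A note on strongly regular function algebras}, Canad. J. Math. {\bf 21} (1969), 912--914.

\end{thebibliography}
\end{document}
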